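\documentclass[11pt,reqno]{amsart}
\usepackage{amssymb,amsmath,mathrsfs}
\usepackage[margin=1.1in]{geometry}
\usepackage{hyperref}
\allowdisplaybreaks
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{remark}[theorem]{Remark}
\def\sE{\mathcal{E}}
\def\sF{\mathcal{F}}
\def\sQ{\mathcal{Q}}
\def\sH{\mathcal{H}}
\def\sA{\mathcal{A}}
\def\sL{\mathcal{L}}
\def\sD{\mathcal{D}}
\def\sG{\mathcal{G}}
\def\R{\mathbb{R}}
\def\Z{\mathbb{Z}}
\def\bP{\mathbb{P}}
\def\bE{\mathbb{E}}
\def\eps{\varepsilon}
\def\<{\langle}
\def\>{\rangle}
\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Int}{int}
\numberwithin{equation}{section}

\begin{document}
\title[Exponential convergence of resistances]{Exponential convergence of resistances and restoration of isotropy on generalized Sierpi\'nski carpets}
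\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the renormalized effective resistances of the domains approximating a generalized Sierpi\'nski carpet converge exponentially fast, as do the resolvents and heat kernels. This holds in every dimension and for every uniformly elliptic conductivity that is periodic, or stationary with a finite range of dependence. The limit is always isotropic.
\end{abstract}
\maketitle

\section{Introduction}\label{sec1}

On $\R^d$, a symmetric diffusion with uniformly elliptic periodic or random coefficients behaves at large scales like a Brownian motion with an effective covariance matrix. If the coefficients have a finite range of dependence, the homogenization error is bounded by a power of the ratio of the two scales \cite{AS}. We prove a counterpart of this statement on generalized Sierpi\'nski carpets ({\it GSC}\,s), where the effective coefficient turns out to be a single number.

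We begin with the setting of \cite{BB99,BBKT}. Fix integers $d\geq2$ and $L\geq3$, and put $F_0:=[0,1]^d$. For $l\in\Z$, let $\sQ_l:=\{L^{-l}(z+F_0):z\in\Z^d\}$ be the cubes of level $l$, and write $\Psi_Q(x):=L^{-l}(z+x)$ when $Q=L^{-l}(z+F_0)$. Let $F_1\subsetneq F_0$ be the union of $m_F$ cubes of $\sQ_1$, subject to the following conditions.
\begin{enumerate}
\item[(SC1)] Every symmetry of $F_0$ maps $F_1$ onto itself.
\item[(SC2)] $F_1$ has connected interior.
\item[(SC3)] If $B\subset F_0$ is a cube made of $2^d$ members of $\sQ_l$, $l\ge1$, then $\Int(F_1\cap B)$ is empty or connected.
\item[(SC4)] The edges of $F_0$ lie in $F_1$.
\end{enumerate}
Let $F_{n+1}$ be the union of the sets $\Psi_Q(F_n)$ over these $m_F$ cubes. The {\it GSC} is $F:=\bigcap_nF_n$. We denote by $\mu_n$ the uniform probability measure on $F_n$ and by $\mu$ its weak limit.

Barlow and Bass \cite{BB89,BB99} constructed Brownian motion on $F$ as a subsequential limit of reflected Brownian motions on $F_n$, and Kusuoka and Zhou \cite{KZ} gave a self-similar construction. Barlow, Bass, Kumagai and Teplyaev \cite[Theorem 1.2]{BBKT} showed that, up to a constant factor, there is only one non-zero conservative local regular Dirichlet form on $L^2(F;\mu)$ that is invariant under all local symmetries of $F$. We fix such a form $(\sE,\sF)$. Its resistance scaling factor $\rho$ and walk dimension $d_w$ satisfy
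\begin{equation}\label{e:rho}
L^{d_w}=\rho\, m_F\geq L^2;
\end{equation}
see \cite[Proposition 5.1]{BB99}.

Let $\Lambda\geq1$, and let $a$ be a random measurable field of symmetric $d\times d$ matrices on $\R^d$, whose law $\bP$ has the following properties.
\begin{enumerate}
\item[(H1)] $\Lambda^{-1}\mathrm{Id}\leq a\leq\Lambda\,\mathrm{Id}$.
\item[(H2)] $\bP$ is invariant under translations by $\Z^d$.
\item[(H3)] The restrictions of $a$ to two sets at distance more than $\Lambda$ are independent.
\end{enumerate}
Deterministic $\Z^d$-periodic fields, and in particular constant matrices, are included. No invariance under rotations or reflections is assumed. We write $\|\cdot\|_p$ for the norm of $L^p(\bP)$. Define
\[
\sE^{(n)}(u,u'):=L^{(d_w-2)n}\int_{F_n}\nabla u(x)\cdot a(L^nx)\nabla u'(x)\,\mu_n(dx)\quad\text{for }u,u'\in W^{1,2}(F_n).
\]
The renormalized effective resistance of $F_n$ in direction $i$ is given by
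\begin{equation}\label{e:R}
R_{n,i}^{-1}:=\inf\big\{\sE^{(n)}(u,u):u\in W^{1,2}(F_n)\cap C(F_n),\ u|_{\{x_i=0\}}=0,\ u|_{\{x_i=1\}}=1\big\}.
\end{equation}
The same formula for $(\sE,\sF)$ defines a number $R_F\in(0,\infty)$, which does not depend on $i$.

When $a$ is a constant multiple of the identity, $R_{n,i}$ stays between two positive constants \cite{BB90,Mc}, and Barlow and Bass \cite[Problem 1]{BB90} asked whether it converges. Cao and Chen \cite{CC} proved that it does on every {\it GSC}, and that the forms and the diffusions converge as well. For constant diagonal $a$ on the standard planar carpet, Barlow, Hattori, Hattori and Watanabe \cite{BHHW} conjectured that $R_{n,1}/R_{n,2}\to1$. This was recently proved by Cao, Chen and Qiu \cite{CCQ}, who leave the case $d\geq3$ open. The main theorems of \cite{CC,CCQ} give no rate of convergence. Our first result is the following.

\begin{theorem}\label{T:1}
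Let $F$ be any GSC and assume {\rm(H1)--(H3)}. There are $C<\infty$ and $\theta\in(0,1)$, depending only on $F$ and $\Lambda$, and a non-random number $\bar a\in[C^{-1},C]$, such that
\[
\big\|R_{n,i}-R_F/\bar a\big\|_4\leq C\theta^n\quad\text{for all }n\geq0\text{ and }1\leq i\leq d.
\]
\end{theorem}

For deterministic $a$, the left side is just $|R_{n,i}-R_F/\bar a|$. So the limit in the Barlow--Bass problem is approached geometrically. Moreover, $R_{n,i}/R_{n,j}=1+O(\theta^n)$ on every {\it GSC}, which answers the question in \cite{CCQ}. For random $a$, the Borel--Cantelli lemma gives an almost sure exponential rate.

The same constant $\bar a$ governs the diffusions. Let $\sL_n$ and $\sL$ be the non-negative self-adjoint operators of $\sE^{(n)}$ on $L^2(F_n;\mu_n)$ and of $\sE$ on $L^2(F;\mu)$. Let $p_n,p$ be their heat kernels and $X^{(n)},X^{(F)}$ their diffusions. Put
\[
U_n:=(1+\sL_n)^{-1},\qquad U:=(1+\bar a\sL)^{-1}.
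\]
Define $J_n:L^2(F;\mu)\to L^2(F_n;\mu_n)$ by letting $J_nf$ be equal, on each level $n$ cube of $F_n$, to the $\mu$-average of $f$ over that cube.

\begin{theorem}\label{T:2}
In the setting of Theorem \ref{T:1}, $C$ and $\theta$ can be chosen so that the following hold.
\begin{enumerate}
\item[\rm(a)] $\big\|\,\|U_n-J_nUJ_n^*\|_{L^2\to L^2}\big\|_4\leq C\theta^n$.
\item[\rm(b)] For each $t>0$ there is $C_t<\infty$ with $\big\|\sup_{x,y\in F}|p_n(t,x,y)-p(\bar at,x,y)|\,\big\|_4\leq C_t\theta^n$.
\item[\rm(c)] For $\bP$-a.e.\ $a$, the forms $\sE^{(n)}$ are Mosco convergent to $\bar a\sE$ in the sense of \cite{KS}. Moreover, whenever $F_n\ni x_n\to x\in F$, the process $X^{(n)}$ started at $x_n$ converges in law in $C([0,\infty);\R^d)$ to $(X^{(F)}_{\bar at})_{t\geq0}$ started at $x$.
\end{enumerate}
\end{theorem}

\begin{remark}\rm
The exponential order in Theorem \ref{T:1} cannot be improved under (H1)--(H3); see Proposition \ref{P:lower}. Our proof uses compactness and gives no explicit value of $\theta$. Stochastic homogenization on nested fractals, which are finitely ramified, is studied in \cite{KK,CJQ}. A quenched invariance principle for i.i.d.\ environments on {\it GSC}\,s is announced as forthcoming work in \cite{CC}; we have not seen that work.
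\end{remark}

Both theorems rest on a rigidity property of $\sE$. It says that invariance under translations between cells already determines the energy. The uniqueness theorem of \cite{BBKT} assumes invariance under all isometries between cells. That of \cite{CCQ}, for the standard planar carpet, assumes invariance under the coordinate reflections.

\begin{theorem}\label{T:3}
Let $B_l$, $l\geq0$, be bilinear forms on $\sF$, not necessarily symmetric. Suppose that for some $C<\infty$, all $l\geq0$ and all $f,g\in\sF$,
\[
|B_l(f,g)|^2\leq C\sE(f,f)\sE(g,g),\qquad B_l(f,g)=\rho\sum_{Q\in\sQ_1,\,Q\subset F_1}B_{l+1}(f\circ\Psi_Q,g\circ\Psi_Q).
\]
Then there is $\beta\in\R$ such that $B_l=\beta\sE$ for every $l$.
\end{theorem}

This is false for the cube $F_0$, so the holes have to enter the proof. We regard the sequences $(B_l)$ as an operator algebra. A blow-up, in the spirit of Hino's work on martingale dimension \cite{Hi}, gives a harmonic function whose gradient is mapped by the whole algebra to gradients of harmonic functions. A second blow-up and the boundary Harnack principle turn it into the positive harmonic function that vanishes on a face of the unbounded carpet. The holes then force the algebra to act on it by scalars.

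To obtain a rate, we compare $\sE^{(n)}$ with $c\sE$ on pairs consisting of a harmonic function on $F$ and one on $F_n$. The defect is exactly additive over cells. If it failed to contract, the normalized defects would converge to a form covered by Theorem \ref{T:3}, and such a form can be removed by changing $c$. This step is inspired by the compactness method of Avellaneda and Lin \cite{AL}. We use \cite{BBKT} and some auxiliary results of \cite{CC}, but not the convergence theorems of \cite{CC,CCQ}.

The paper is arranged as follows. Section \ref{sec2} collects energy estimates. Theorem \ref{T:3} is proved in Section \ref{sec3}, and the decay of the defect in Section \ref{sec4}. Theorems \ref{T:1} and \ref{T:2} are deduced in Section \ref{sec5}. Appendix \ref{secA} treats harmonic functions near a face, and Appendix \ref{secB} contains three facts on the arrangement of cells.

\medskip
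We list here some notation used in several sections.

\smallskip
$\sQ_l(F)$, $F_Q$, $\sE_Q$: cells of level $l$, the copy of $F$ in $Q$, and its energy; Section \ref{sec21}

$K$, $\Sigma_i$, $r_i$: the unbounded carpet, the hyperplane $\{x_i=0\}$, and its reflection; Section \ref{sec21}

$Q^*$, $l_0$: a neighborhood of $Q$, and a fixed large level; Section \ref{sec22}

$h_i$: the potential between the faces $\{x_i=0\}$ and $\{x_i=1\}$ of $F$; Section \ref{sec23}

$\sH_Q$, $\partial_Q$, $\sA$: the space of gradients, the gradient, and the algebra; Section \ref{sec31}

$W^c_{n,Q}$, $Z^c_{n,Q}$, $e_m(c)$: the defect and its norms; Section \ref{sec41}

\section{Energy estimates on {\it GSC}\,s}\label{sec2}

In this section, we record the known estimates that we need and draw two consequences. The constants $C$ may change from line to line. Unless they refer to a given function or operator, they depend only on $F$ and $\Lambda$. We write $\sE(f)$ for $\sE(f,f)$, and similarly for other forms.

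\subsection{Cells and energy measures}\label{sec21}\

\smallskip
\noindent(\textbf{\emph{Cells}}). The members of $\sQ_l(F):=\{Q\in\sQ_l:Q\subset F_l\}$ are the \emph{cells} of level $l$. For any $Q\in\sQ_l$, put $F_Q:=\Psi_Q(F)$, $\sF_Q:=\{f:f\circ\Psi_Q\in\sF\}$ and $\sE_Q(f):=\rho^l\sE(f\circ\Psi_Q)$. The cells of $F_Q$ are the images of those of $F$. A \emph{facet} is a face of dimension $d-1$.

\smallskip
The following facts are known; see \cite{BB99,BBKT} and \cite[Section 3 and Appendix A]{CC}. For the calculus of energy measures we refer to \cite[Section 4.3]{CF}.
\begin{enumerate}
\item[(F1)] $\sE$ is invariant under the symmetries of $F_0$, and $\sE(f)=\sum_{Q\in\sQ_l(F)}\sE_Q(f)$ for $f\in\sF$. A continuous function on $F$ that belongs to $\sF_Q$ on each cell of level $l$ belongs to $\sF$.
\item[(F2)] The energy measure $\mu_{\<f\>}$, normalized to have mass $\sE(f)$, has no atoms and does not charge the boundary of any cell. Moreover, $\mu_{\<f\>}(Q)=\sE_Q(f)$ for each cell $Q$.
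\item[(F3)] $\sE$ vanishes only on constants, satisfies the elliptic Harnack inequality (EHI), and $\sF$ embeds compactly in $L^2(F;\mu)$. If a facet of a cell lies in $\partial F_0$, its intersection with $F$ has positive capacity.
\end{enumerate}
For Borel $V\subset\R^d$ we write $\sE_V(f):=\mu_{\<f\>}(V)$, and $\sE^{(n)}_V(u)$ for the part of the integral $\sE^{(n)}(u)$ over $V$. A function is \emph{harmonic} in an open set $V$ if it is locally in the domain of the form, and is orthogonal in energy to the continuous functions in that domain with compact support in $V$. By (F3) and compactness,
\begin{equation}\label{e:bP}
\textstyle\int_Ff^2d\mu\leq C\sE(f)\quad\text{if $f\in\sF\cap C(F)$ vanishes on a facet of }F_0.
\end{equation}

\noindent(\textbf{\emph{Unbounded carpets}}). Let $K:=\bigcup_{n\geq0}L^nF$. Let $\Sigma_i$ be the hyperplane $\{x_i=0\}$ and $r_i$ the reflection in it. For $I\subset\{1,\dots,d\}$, let $K_I$ be the union of the images of $K$ under the group generated by $\{r_i:i\in I\}$. Energy on $K_I$ is defined cell by cell. We only use sets $K_I$ whose bounded parts are similar to open parts of $F$, so all local results on $F$ apply to them.

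\subsection{Poincar\'e and Caccioppoli inequalities}\label{sec22}
Two-sided heat kernel estimates hold on $F$ and on the unbounded pre-carpet $\bigcup_nL^nF_n$ \cite{BB99}. They are equivalent to volume doubling together with Poincar\'e and cutoff Sobolev inequalities, and these conditions are stable under bounded changes of the form; see \cite{BBK,AB,GHL}, and \cite[Remark 2.9]{KM} for bounded spaces. Small balls of $F_n$ are rescaled balls of the pre-carpet. Hence all these estimates hold for $\sE^{(n)}$, uniformly in $n$ and in $a$ satisfying (H1), with time scale $r^{d_w}$ at distances $r\geq L^{-n}$.

We use them in the following form. Let $tQ$ be the cube concentric with $Q$ and $t$ times as large. There are integers $M\geq4$ and $l_0$ such that, with $Q^*:=\Int((2M+1)Q)$, every cell $Q$ of level $l\geq l_0$ satisfies
\begin{gather}
L^{ld_w}\inf_{b\in\R}\int_{7Q}(f-b)^2d\mu\leq C\sE_{Q^*}(f),\label{e:PI}\\
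\sE_{3Q}(h)\leq CL^{ld_w}\int_{5Q}h^2d\mu.\label{e:Cac}
\end{gather}
Here $h$ is harmonic, or non-negative and subharmonic, in $\Int(5Q)$. Inequality \eqref{e:Cac} follows from the cutoff Sobolev inequality by testing with $h$ times the square of a cutoff function. Both inequalities also hold for $(\sE^{(n)},\mu_n)$ when $n\geq l$. By the mean value inequality and \eqref{e:PI},
\begin{equation}\label{e:osc}
\osc_{F\cap5Q}h\leq C\big(\rho^{-l}\sE_{Q^*}(h)\big)^{1/2}\quad\text{if $h$ is harmonic in }Q^*.
\end{equation}
By EHI and \eqref{e:Cac}, a locally bounded sequence of harmonic functions on an open subset of $F$ has a subsequence that converges locally uniformly and locally in energy. The sets $Q^*$ of any one level have bounded overlap. We will use these two facts without further comment.

\smallskip
\noindent(\textbf{\emph{Patterns}}). The \emph{pattern} of $Q\in\sQ_l(F)$ is the set of $z\in\{-M,\dots,M\}^d$ for which $Q+L^{-l}z$ is a cell. It determines $F\cap Q^*$ and $F_{l+m}\cap Q^*$ up to homothety. For large $l$, the set $Q^*$ cannot meet two opposite facets of $F_0$, so the image of $Q$ in a suitable corner cell of level $1$ has the same pattern as $Q$. Thus the set of patterns eventually increases with the level. We take $l_0$ so large that it is the same at all levels $l\geq l_0$, and that the next lemma holds.

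\smallskip
For $f\in\sF$, let $f^Q$ be the function that is harmonic in $Q^*$ and equal to $f$ quasi-everywhere outside $Q^*$. Define $u^Q$ for $u\in W^{1,2}(F_n)$ in the same way.

\begin{lemma}\label{L:repl}
For $l\geq l_0$ and $f$ in the domain of $\sL$,
\[
\sum_{Q\in\sQ_l(F)}\sE(f-f^Q)\leq CL^{-ld_w}\|\sL f\|^2_{L^2}.
\]
The same holds for $\sE^{(n)}$ and $\sL_n$ if $n\geq l$.
\end{lemma}
\begin{proof}
Let $w=f-f^Q$. Take an ancestor $Q'$ of $Q$, a fixed number of generations back, with $Q^*\subset7Q'$ and $\mu(Q^*)\leq\mu(Q')/2$. Since $w$ vanishes off $Q^*$, inequality \eqref{e:PI} for $Q'$ gives $\|w\|_{L^2}^2\leq CL^{-ld_w}\sE(w)$. As $\sE(w)=\sE(f,w)=\int_{Q^*}w\,\sL f\,d\mu$, we get $\sE(w)\leq CL^{-ld_w}\int_{Q^*}(\sL f)^2d\mu$. Now sum over $Q$. The proof on $F_n$ is identical.
\end{proof}

\subsection{The potential between opposite faces}\label{sec23}
Let $h_i\in\sF\cap C(F)$ be the minimizer defining $R_F$ in direction $i$; see \cite[Section 5]{CC}. Put $\iota_j(x):=r_jx+e_j$, where $e_j$ is the $j$th unit vector. By uniqueness, $h_i\circ\iota_i=1-h_i$, and $h_i\circ\iota_j=h_i$ for $j\neq i$. The set $F\setminus\Sigma_i$ is connected \cite[Lemma A.1]{CC}, so $h_i>0$ there by EHI.

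Call a cell a \emph{bottom cell} if it meets $\Sigma_1$. For such a cell, let $F_Q^{\rm top}:=\Psi_Q(F\cap\{x_1=1\})$.

\begin{lemma}\label{L:h}
For every $n\geq0$ the following hold.
\begin{enumerate}
\item[\rm(a)] $\sE_{\{x_1\leq L^{-n}\}}(h_1)\leq2^{-n}\sE(h_1)$.
\item[\rm(b)] $\sum_Q\min_{F_Q^{\rm top}}h_1\leq\rho^{-n}$, where the sum is over the bottom cells of level $n$.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $g_n$ be equal to $h_1\circ\Psi_Q^{-1}$ on each bottom cell of level $n$, and to $1$ elsewhere. Then $g_n\in\sF\cap C(F)$, and $g_n$ is harmonic in $\{0<x_1<L^{-n}\}$.

(a) We have $h_1=1/2$ on $\{x_1=1/2\}$, so $h_1\leq1/2$ on $\{x_1\leq1/2\}$. If $h_1\leq2^{-n}$ on $\{x_1\leq L^{-n}\}$, then the maximum principle gives $h_1\leq2^{-n}g_n$ there, whence $h_1\leq2^{-n-1}$ on $\{x_1\leq L^{-n-1}\}$. By induction, the left side of (a) is at most $\sE(h_1\wedge t)=\sE(h_1,h_1\wedge t)$ with $t=2^{-n}$. This equals $t\sE(h_1)$, because $h_1\wedge t-th_1$ vanishes on both facets.

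(b) Suppose that $f\in\sF\cap C(F)$ vanishes on $\Sigma_1$ and $f\geq b$ on $\{x_1=1\}$. For $s>0$, the function $(h_1+s(f-bh_1))\wedge1$ is a competitor for $R_F$. Hence $\sE(h_1+s(f-bh_1))\geq\sE(h_1)$, and letting $s\to0$ gives $\sE(f,h_1)\geq b\sE(h_1)$. Therefore
\[
\sE(h_1)=\sE(h_1,g_n)=\rho^n\sum_Q\sE(h_1\circ\Psi_Q,h_1)\geq\rho^n\sE(h_1)\sum_Q\min_{F_Q^{\rm top}}h_1.\qedhere
\]
\end{proof}

\section{Translation invariant forms}\label{sec3}

In this section, we prove Theorem \ref{T:3}. The field $a$ plays no role here. The two appendices, which rely only on Section \ref{sec2}, will be used.

\subsection{An operator algebra}\label{sec31}\

\smallskip
\noindent(\textbf{\emph{Gradients}}). Let $Q\in\sQ_l$. For $j\geq l$, form the orthogonal sum of the Hilbert spaces $(\sF_R/\R,\sE_R)$ over the level $j$ cells $R$ of $F_Q$. By (F1), restriction embeds each sum isometrically in the next. Let $\sH_Q$ be the completion of their union, and let $\partial_Qf\in\sH_Q$ be the class of $f\in\sF_Q$. Then $\sH_Q=\bigoplus_R\sH_R$ for each $j$. This is a concrete model of the space of $1$-forms in \cite{CS}.

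\smallskip
\noindent(\textbf{\emph{The algebra $\sA$}}). Let $\sA$ be the set of families $X=(X_Q)$, indexed by the cubes of all levels, such that
\begin{itemize}
\item $X_Q$ is a bounded operator on $\sH_Q$, and $X_Q=\bigoplus_RX_R$ in each of the above decompositions;
\item the translation between two cubes $Q,Q'$ of the same level carries $X_Q$ to $X_{Q'}$.
\end{itemize}
All $X_Q$ have the same norm $\|X\|$. A family given only at sufficiently fine levels extends uniquely by direct sums. The map $X\mapsto X_{F_0}$ identifies $\sA$ with the commutant of the partial isometries $\sH_R\to\sH_{R'}$ given by translations between cells. So $\sA$ is a real $*$-algebra of operators that contains the spectral projections of its self-adjoint elements.

\smallskip
Let $G$ be the group of signed permutation matrices. A \emph{grid map} is a map $\phi(x)=L^jgx+t$ with $j\in\Z$, $g\in G$ and $t\in\bigcup_nL^{-n}\Z^d$. Pull-back by $\phi$ induces an isometric $*$-automorphism $X\mapsto X^\phi$ of $\sA$, which does not depend on $t$. We write $X\partial f=\partial f'$ on a set if $X_Q\partial_Qf=\partial_Qf'$ for each cell with $F_Q$ in that set. Thus
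\begin{equation}\label{e:cov}
X\partial f=\partial f'\quad\text{implies}\quad X^\phi\partial(f\circ\phi)=\partial(f'\circ\phi).
\end{equation}

The main result of this section is the following.

\begin{proposition}\label{P:rigid}
Every element of $\sA$ is a real multiple of the identity.
\end{proposition}

Its proof is given in Subsection \ref{sec33}. We start from what \cite{BBKT} says about $\sA$.

\begin{lemma}\label{L:fin}
Every self-adjoint $G$-invariant element of $\sA$ is a scalar, and $\dim\sA<\infty$.
\end{lemma}
\begin{proof}
Let $Y$ be self-adjoint and $G$-invariant. We may assume $Y\geq1$. Then $\sE^Y(f):=\<Y_{F_0}\partial_{F_0}f,\partial_{F_0}f\>$ is comparable to $\sE$, and
\[
\sE^Y(f)=\sum_{Q\in\sQ_l(F)}\<Y_Q\partial_Qf,\partial_Qf\>\quad\text{for each }l\ge0.
\]
So $(\sE^Y,\sF)$ is closed, regular, local and conservative. Every isometry between two cells of level $l$ carries one summand to the other. Hence the form is invariant under the local symmetries in the sense of \cite[Definition 2.15]{BBKT}.

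It is also Markovian. Indeed, let $f\in\sF\cap C(F)$, let $\eta\in C^1(\R)$ with $|\eta'|\leq1$, and pick $x_Q\in F_Q$. The function $s\mapsto\eta(s)-\eta'(f(x_Q))s$ has Lipschitz constant $o(1)$ on $f(F_Q)$, uniformly in $Q$ as $l\to\infty$. Hence $\sum_Q\|\partial_Q\eta(f)-\eta'(f(x_Q))\partial_Qf\|^2\to0$, which gives $\sE^Y(\eta(f))\leq\sE^Y(f)$.

By \cite[Theorem 1.2]{BBKT}, $\sE^Y$ is a multiple of $\sE$. The same applies to the dilates of $Y$, and additivity shows that the multiple is the same at every level. So $Y$ is a scalar.

If $P\in\sA$ is a non-zero orthogonal projection, the scalar $\sum_{g\in G}P^g$ is at least $1$. Hence $\sA$ contains at most $\#G$ mutually orthogonal non-zero projections, and $1=P_1+\dots+P_s$ with each $P_i$ minimal. The self-adjoint elements of $P_i\sA P_i$ are multiples of $P_i$. Applying this to $X^*X$ and $XX^*$, we see that $P_i\sA P_i$ is a real normed division algebra. It has dimension at most $4$ by the Gelfand--Mazur theorem. Finally, if $0\neq Z\in P_i\sA P_j$, then $X\mapsto Z^*X$ embeds $P_i\sA P_j$ in $P_j\sA P_j$.
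\end{proof}

\subsection{Parallel functions}\label{sec32}
Call a harmonic function $h$ on an open set $V$ \emph{parallel} if for every $X\in\sA$ there is a harmonic function $h_X$ on $V$ with $X\partial h=\partial h_X$. Parallel functions form a linear space, and by \eqref{e:cov} they remain parallel under grid maps. If $V$ is connected, a locally uniform limit of parallel functions is parallel. Indeed, the corresponding functions $h_X$ have locally bounded energies, so by \eqref{e:osc} they converge along a subsequence once they are normalized at one point.

\begin{lemma}\label{L:par}
There are a cell $Q$ and a parallel function $h$ on $F\cap\Int(3Q)$ with $\sE_Q(h)=1$.
\end{lemma}
\begin{proof}
For $\xi\in\sH_{F_0}$ and $Q\in\sQ_l(F)$, put
\[
d_Q(\xi)^2:=\inf\Big\{\sum_{R\in\sQ_l(F),\ R\subset\overline{Q^*}}\|\xi_R-\partial_Rg\|^2:\ g\in\sF\text{ is harmonic in }Q^*\Big\},
\]
where $\xi_R$ is the component of $\xi$ in $\sH_R$. We claim that $\sum_{Q\in\sQ_l(F)}d_Q(\xi)^2\to0$ as $l\to\infty$. The sum is a squared seminorm bounded by $C\|\xi\|^2$. So it is enough to consider $\xi=\partial_Sf\in\sH_S\subset\sH_{F_0}$, where $S$ is a cell and $f$ is in the domain of $\sL$. These vectors span a dense subspace, since functions in $\sF_S\cap C(F_S)$ extend to $F$ by repeated reflection. For such $\xi$, the terms with $Q^*\subset S$ are handled by Lemma \ref{L:repl}, and those with $Q^*\cap S=\emptyset$ vanish. The others are bounded by $\sE_{Q^*}(f)$, and their sum tends to $0$ by (F2). This proves the claim.

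Fix $f\in\sF$ with $\sE(f)=1$ and a basis $(X_i)$ of $\sA$. Then $\delta_l:=l^{-1}+\sum_Q\sum_id_Q(X_i\partial f)^2\to0$. By comparing sums over $Q$, we find $Q_l\in\sQ_l(F)$ with $\sE_{Q_l}(f)>0$ and
\[
\sE_{Q_l^*}(f)+\delta_l^{-1}\sum_id_{Q_l}(X_i\partial f)^2\leq C\sE_{Q_l}(f).
\]
In particular, $d_{Q_l}(X\partial f)^2\leq C\delta_l\|X\|^2\sE_{Q_l}(f)$ for all $X\in\sA$.

Along a subsequence, every $Q_l$ has the pattern of one fixed cell $Q$ of level $l_0$. Transfer $f|_{Q_l^*}$ to $Q^*$ by the homothety, and normalize it to get $f_l$ with $\sE_Q(f_l)=1$ and $\sE_{Q^*}(f_l)\leq C$. Homotheties act isometrically on $\sA$. So for each $X\in\sA$ there are functions $g_{l,X}$, harmonic in $Q^*$, such that the norm of $X\partial f_l-\partial g_{l,X}$ over $Q^*$ tends to $0$. After subtracting constants and passing to a subsequence, $g_{l,X}$ converges uniformly and in energy on $3Q$, for $X=1$ and for each $X=X_i$. The limit for $X=1$ is the required function.
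\end{proof}

Suppose that two cells $R,R'$ of the same level share a facet, and let $r$ be the reflection in it. Let $h$ be harmonic near a point $z\in F$ in the relative interior of this facet. Divide $(h-h\circ r)|_{F_R}$ by the copy of $h_1$ on $F_R$ that vanishes on the facet. By Proposition \ref{P:BHP}(a), the quotient extends continuously to the facet near $z$. We call its value at $z$ a \emph{normal derivative} of $h$.

\begin{lemma}\label{L:flux}
If $h$ is harmonic in $\Int(3Q)$ and $\sE_Q(h)>0$, then some normal derivative of $h$ is not zero.
\end{lemma}
\begin{proof}
Suppose that they all vanish. In this proof, cells and grid hyperplanes have the level of $Q$. We show that $h|_{F_R}$ is $\sE_R$-harmonic near $z$, for each cell $R$ and each $z\in F_R\cap\Int(3Q)$. A partition of unity on $F_Q$ then gives $\sE_Q(h)=0$, a contradiction.

We use induction on the number of grid hyperplanes through $z$. The claim is clear when there is none. For each cell $R'\ni z$, fold $R'$ onto $R$ by reflections in these hyperplanes, and let $h_{R'}$ be the resulting copy of $h|_{F_{R'}}$ on $F_R$. Unfolding test functions shows that $\sum_{R'}h_{R'}$ is $\sE_R$-harmonic near $z$.

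Let $R',R''\ni z$ share a facet. Then $h_{R'}-h_{R''}$ vanishes on a facet $\Sigma\ni z$ of $R$. Points near $z$ and off $\Sigma$ lie on fewer hyperplanes, so this difference is $\sE_R$-harmonic near them. By Proposition \ref{P:BHP}(a), its quotient by the copy of $h_1$ extends continuously to $\Sigma$ near $z$. The extension vanishes in the relative interior of $\Sigma$, which is dense in $F_R\cap\Sigma$. By Proposition \ref{P:BHP}(b), $h_{R'}-h_{R''}$ is $\sE_R$-harmonic near $z$. By Lemma \ref{L:geo}(a), the same is then true for any two cells containing $z$. As the sum and all differences are harmonic, so is $h_R$.
\end{proof}

Let $d_0\in\{1,\dots,d-1\}$ be the largest integer such that every level $1$ cube in $F_0$ that meets a $d_0$-dimensional face of $F_0$ is a cell.

\begin{lemma}\label{L:v}
There are a set $I\ni1$ with $\#I=d_0+1$ and a parallel function $v$ on $K_I$ that is odd in $x_1$, even in $x_i$ for $i\in I\setminus\{1\}$, and positive on $K\setminus\Sigma_1$.
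\end{lemma}
\begin{proof}
By Lemmas \ref{L:par} and \ref{L:flux}, near some relative interior point of the facet between two cells $R,R'$ there is a parallel function $w=\pm(h-h\circ r)$ that is positive on the side of $R$. Apply Lemma \ref{L:geo}(b) to a small cell of $F_R$ that rests on this facet and lies in this neighborhood. We obtain a point of the facet near which, after a grid map, $F$ coincides with $K_I$ and $r=r_1$. Averaging over the reflections $r_i$, $i\in I\setminus\{1\}$, we may assume that $w$ has the stated parities near $0$. Then $w|_K$ is harmonic near $0$ off $\Sigma_1$.

Let $s_n:=w(L^{-n}e_1)$. For large $n$, Proposition \ref{P:BHP}(c) gives $\max_{L^{-n}F}w\leq Cs_n$, and EHI gives $s_{n-1}\leq Cs_n$. So the parallel functions $w(L^{-n}\cdot)/s_n$ are locally bounded on $K_I$. A subsequential limit $v$ is parallel, is non-negative on $K$, and has $v(e_1)=1$. By EHI it is positive on the connected set $K\setminus\Sigma_1$.
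\end{proof}

Put $v_1:=v|_K$. By Proposition \ref{P:BHP}(d), $v_1$ is invariant under the permutations of $x_2,\dots,x_d$, and there is $\kappa>0$ with
\begin{equation}\label{e:hom}
v_1(Lx)=\kappa v_1(x).
\end{equation}
Let $v_i$ be obtained from $v_1$ by exchanging $x_1$ and $x_i$. On the cube, $v_i$ would be the coordinate $x_i$. We need two properties of these functions. In the first, $\Omega:=(F\cap[0,1)^d)\setminus\Sigma_1$, which is connected by \cite[Lemma A.1]{CC}.

\begin{lemma}\label{L:Liou}
Let $Z\subset K$ be closed, with $K\cap\Sigma_1\subset Z=LZ$. Let $f$ be continuous and of locally finite energy on $K$, zero on $Z$ and harmonic off $Z$. Suppose that $\sup_{n\ge0}\kappa^{-n}\max_{L^nF}|f|<\infty$.
\begin{enumerate}
\item[\rm(a)] If $Z=K\cap\Sigma_1$, then $f$ is a multiple of $v_1$.
\item[\rm(b)] If $Z\cap\Omega$ contains a compact set $E$ of positive capacity, then $f=0$.
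\end{enumerate}
\end{lemma}
\begin{proof}
The functions $f_n:=\kappa^{-n}|f(L^n\cdot)|$ are uniformly bounded on $F$. They are subharmonic in $\Omega$ by Lemma \ref{L:sub}. Choose $0\leq\varphi\in\sF\cap C(F)$ that vanishes near $0$ and equals $1$ on $F\setminus[0,1)^d$. Let $b$ be harmonic in $\Omega$ with boundary values $\varphi$. The maximum principle and Proposition \ref{P:BHP}(a) give $f_n\leq Cb\leq C'v_1$ on a neighborhood of $0$ that does not depend on $n$. By \eqref{e:hom},
\[
t:=\sup_{K\setminus\Sigma_1}|f|/v_1<\infty.
\]
Part (a) follows by applying Proposition \ref{P:BHP}(d) to $(t+1)v_1+f$.

For (b), let $b'$ be the equilibrium potential of $E$ in $\Omega$. It is positive, since $\Omega$ is connected. Hence $b'/v_1$ is bounded below near $0$ by Proposition \ref{P:BHP}(a). The function $tv_1-f_n$ is non-negative, is superharmonic in $\Omega$, and equals $tv_1$ on $E$. So
\[
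tv_1-f_n\geq t\,(\min_Ev_1)\,b'\geq\delta tv_1
\]
near $0$, where $\delta>0$ and the neighborhood do not depend on $n$. By \eqref{e:hom}, $t\leq(1-\delta)t$, and so $t=0$.
\end{proof}

The second property is the first place where the holes of $F$ are used.

\begin{lemma}\label{L:noY}
There are no $Y\in\sA$ and $j\neq1$ such that $Y\partial v_1=\partial v_j$ on $K$.
\end{lemma}
\begin{proof}
If such a $Y$ exists for one $j\neq1$, then by permuting coordinates it exists for each $j\neq1$.

\smallskip
\noindent\textbf{Case 1}: $d_0\leq d-2$. Take $j\notin I$. Since $v$ is parallel, $v_j$ is the restriction to $K$ of a harmonic function on $K_I$. The set $K$ is a neighborhood in $K_I$ of the point $\sum_{i\neq j}e_i$. At this point the non-negative function $v_j$ vanishes, and it does not vanish identically nearby. This contradicts EHI.

\smallskip
\noindent\textbf{Case 2}: $d_0=d-1$. Now every cube in $F_0$, of any level, that meets $\Sigma_1$ is a cell. Take $j=2$. Let $2b>0$ be the minimum of $v_2$ on $F\cap\{x_2=1/L\}$. Choose a power $\delta$ of $1/L$ with $v_2\leq b$ on $F\cap\{x_2\leq\delta\}$. For large $n$, let $\mathcal B$ be the set of level $n$ cubes in
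\[
[0,L^{-n}]\times[\delta,1/L]\times[0,1/L]^{d-2}.
\]
It consists of $L^{(n-1)(d-2)}$ rows in direction $e_2$. Hence
\begin{equation}\label{e:rows}
\sum_{Q\in\mathcal B}\osc_{F_Q}v_2\geq bL^{(n-1)(d-2)}.
\end{equation}
For $Q\in\mathcal B$, let $\hat Q$ be its ancestor $j_0$ generations back, where $j_0$ is fixed so that $Q^*\subset3\hat Q$. The function $v_2$ is harmonic in $Q^*$, and $\sE_{Q^*}(v_2)\leq\|Y\|^2\sE_{Q^*}(v_1)$. The function $v_1$ is subharmonic, and $v_1\leq Ch_1$ on $F\cap[0,1/2]^d$ by Proposition \ref{P:BHP}(a). So \eqref{e:osc} and \eqref{e:Cac} give
\[
\osc_{F_Q}v_2\leq C\big(\rho^{-n}\sE_{3\hat Q}(v_1)\big)^{1/2}\leq C\max_{F\cap5\hat Q}h_1.
\]
Each set $F\cap5\hat Q$ is covered by bottom cells of level $n-j_0-1$, and each of these cells is used for a bounded number of $Q$. By Proposition \ref{P:BHP}(c) and Lemma \ref{L:h}(b), the left side of \eqref{e:rows} is at most $C\rho^{-n}$. Letting $n\to\infty$ gives $\rho L^{d-2}\leq1$. This contradicts \eqref{e:rho}, because $m_F<L^d$.
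\end{proof}

\subsection{Proof of Theorem \ref{T:3}}\label{sec33}

\begin{proof}[Proof of Proposition \ref{P:rigid}]
For $X\in\sA$, normalize $v_X$ by $v_X(0)=0$. The map $X\mapsto v_X$ is linear and $\sA$ is finite dimensional, so $\max_F|v_X|\leq C\|X\|$. By \eqref{e:cov} and \eqref{e:hom}, $\max_{L^nF}|v_X|\leq C\kappa^n\|X\|$. Thus the growth condition of Lemma \ref{L:Liou} holds.

\smallskip
\noindent\textbf{Step 1}. We show that $\partial v_1$ is an eigenvector of every $X\in\sA$. Write $\sA=\bigoplus_S\sA_S$, where $S\subset\{1,\dots,d\}$, and $\sA_S$ consists of those $X$ with $X^{r_i}=-X$ for $i\in S$ and $X^{r_i}=X$ for $i\notin S$.

Let $X\in\sA_S$ and $D:=(S\mathbin{\triangle}\{1\})\cap I$. By \eqref{e:cov}, $v_X$ is odd in $x_i$ for $i\in D$ and even in $x_i$ for $i\in I\setminus D$. So $v_X|_K$ vanishes on $\bigcup_{i\in D}\Sigma_i$ and is harmonic on the rest of $K$. We apply Lemma \ref{L:Liou}, after permuting coordinates if necessary.
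\begin{itemize}
\item If $D=\{1\}$, then $v_X$ is a multiple of $v_1$. This covers $S=\emptyset$.
\item If $D=\{j\}$ with $j\neq1$, then $v_X$ is a multiple of $v_j$, and so $v_X=0$ by Lemma \ref{L:noY}.
\item If $\#D\geq2$, then $v_X=0$ by Lemma \ref{L:Liou}(b) and (F3).
\end{itemize}
It remains to consider $D=\emptyset$. Let $s$ exchange $x_1$ and $x_2$. Lemma \ref{L:Liou}(b), applied to $(v_X-v_X\circ s)1_{\{x_1>x_2\}}$ with $Z=K\cap\{x_1\leq x_2\}$, gives $v_X=v_X\circ s$ on $K$. Since $X^*X\in\sA_\emptyset$, we have $X^*\partial v_X=X^*X\partial v_1=\lambda\partial v_1$ for some $\lambda\in\R$. Applying \eqref{e:cov} with $s$, we obtain
\[
(X^*)^sX\partial v_1=(X^*)^s\partial v_X=\lambda\partial v_2.
\]
So $\lambda=0$ by Lemma \ref{L:noY}, and again $X\partial v_1=0$.

We have shown that $X\partial v_1=0$ whenever $S\cap I\neq\emptyset$. Since $\#I\geq2$ and $v_1$ is symmetric in $x_2,\dots,x_d$, this extends to all $S\neq\emptyset$. Consequently, for each $i$ there is a linear functional $\lambda_i$ on $\sA$ with
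\[
X\partial v_i=\lambda_i(X)\partial v_i\quad\text{on }K.
\]
Each $\lambda_i$ is multiplicative, satisfies $\lambda_i(X^*)=\lambda_i(X)$, and is invariant under $r_1,\dots,r_d$. Permutations of the coordinates permute the $\lambda_i$.

\smallskip
\noindent\textbf{Step 2}. We show that all $\lambda_i$ are equal. The idea is that a current confined to columns would be stopped by a hole; compare \cite{Ka}. Suppose that they are not all equal. By symmetry, $\lambda_j\neq\lambda_1$ for every $j\geq2$. On $F$, define
\[
\psi_0:=\prod_{j=2}^dv_j\cdot(v_j\circ\iota_j).
\]
It vanishes on the lateral facets $\{x_j=0\}$ and $\{x_j=1\}$, $j\geq2$, and is positive elsewhere. By Lemma \ref{L:geo}(c), $K$ contains a column of unit cells in direction $e_1$ that starts on $\Sigma_1$ and is followed by a cube that is not a cell. Translate $\psi_0$ to the first cell, continue it along the column by reflection, and extend it by $0$. The resulting function $\psi$ is continuous on $K$ and has finite energy.

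On a cell of the column, each factor $\psi'$ of $\psi$ is obtained from some $v_j$, $j\geq2$, by translations and coordinate reflections. So for every subcell $R$ and every $X\in\sA$,
\[
\lambda_1(X)\sE_R(v_1,\psi')=\<X_R\partial_Rv_1,\partial_R\psi'\>=\<\partial_Rv_1,X_R^*\partial_R\psi'\>=\lambda_j(X)\sE_R(v_1,\psi').
\]
Hence the mutual energy measure of $v_1$ and $\psi'$ vanishes. By the Leibniz rule, so does that of $v_1$ and $\psi$. As $v_1\psi$ has compact support and vanishes on $\Sigma_1$,
\[
0=\sE(v_1,v_1\psi)=\int\psi\,d\mu_{\<v_1\>}.
\]
The first cell of the column has a subcell that meets $\Sigma_1$ and avoids the lateral facets. On this subcell $v_1$ must be constant. This is impossible, since $v_1$ is zero on $\Sigma_1$ and positive off it.

\smallskip
\noindent\textbf{Step 3}. By Steps 1 and 2, $\lambda_1$ is $G$-invariant. Let $X\in\sA$ and $X_0:=X-\lambda_1(X)$. By Lemma \ref{L:fin}, $\sum_{g\in G}(X_0^*X_0)^g$ is a scalar. It is annihilated by $\lambda_1$, so it is zero. Its terms are non-negative, so $X_0=0$.
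\end{proof}

\begin{proof}[Proof of Theorem \ref{T:3}]
On the level $j$ sum used to construct $\sH_Q$, consider the form $\sum_R\rho^jB_j(f_R\circ\Psi_R,g_R\circ\Psi_R)$. These forms are consistent in $j$ and uniformly bounded. They are therefore represented by an element of $\sA$, and Proposition \ref{P:rigid} applies.
\end{proof}

\section{Decay of the energy defect}\label{sec4}

In this section, we prove the key estimate, Proposition \ref{P:decay}. We regard random variables as functions of $a$. Harmonic extensions depend continuously on $a\in L^1_{\rm loc}$, so the random quantities below are measurable.

\subsection{The defect}\label{sec41}\

\smallskip
\noindent(\textbf{\emph{Transfer maps}}). Let $n\geq l_0$. For a vertex $p$ of a level $n$ cell and a function $f$ on $F$, let $f_p$ be the $\mu$-average of $f$ over the level $n$ cells containing $p$. For $u$ on $F_n$, define $u_p$ in the same way with $\mu_n$. On $R\in\sQ_n(F)$, set
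\begin{align*}
(T_nf)\circ\Psi_R(x)&:=\sum_{\sigma\in\{0,1\}^d}f_{\Psi_R(\sigma)}\prod_{i=1}^dx_i^{\sigma_i}(1-x_i)^{1-\sigma_i},\\
(S_nu)\circ\Psi_R&:=\sum_{\sigma\in\{0,1\}^d}u_{\Psi_R(\sigma)}\prod_{i=1}^dh_i^{\sigma_i}(1-h_i)^{1-\sigma_i}.
\end{align*}
Interpolations of this kind go back to \cite{BB90,KZ}. The pieces agree on common faces, so $T_nf\in W^{1,2}(F_n)\cap C(F_n)$ and $S_nu\in\sF\cap C(F)$. Both maps preserve constants and make sense for locally defined functions. By \eqref{e:PI}, the values $f_p$ at the vertices of $R$ differ from the average of $f$ over $R$ by at most $C(\rho^{-n}\sE_{R^*}(f))^{1/2}$, and likewise for $u$. Hence
\begin{equation}\label{e:TS}
\begin{aligned}
\sE^{(n)}_R(T_nf)+L^{nd_w}\int_R(T_nf-J_nf)^2d\mu_n&\leq C\sE_{R^*}(f),\\
\sE_R(S_nu)+L^{nd_w}\int_R(S_nu-J_n^*u)^2d\mu&\leq C\sE^{(n)}_{R^*}(u).
\end{aligned}
\end{equation}

\noindent(\textbf{\emph{Defect}}). For $c\in\R$ and a cell $Q$ of level at most $n$, define
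\[
W^c_{n,Q}(f,u):=\sE^{(n)}_Q(T_nf,u)-c\,\sE_Q(f,S_nu).
\]
This is additive under subdivision of $Q$. If the level of $Q$ is at least $l_0$, put
\[
Z^c_{n,Q}(f):=\sup\big\{|W^c_{n,Q}(f,u)|:u\text{ is $\sE^{(n)}$-harmonic in }Q^*,\ \sE^{(n)}_{Q^*}(u)\leq1\big\}.
\]
Finally, for $m\geq0$, let
\[
e_m(c):=\sup\big\{\|Z^c_{l_0+m,Q}(h)\|_4:Q\in\sQ_{l_0}(F),\ h\text{ is $\sE$-harmonic in }Q^*,\ \sE_{Q^*}(h)\leq1\big\}.
\]
In this section, $h$ always denotes a non-random function.

\begin{proposition}\label{P:decay}
There are $C<\infty$ and $\theta_0\in(0,1)$, depending only on $F$ and $\Lambda$, and a number $\bar a\in[-C,C]$, such that $e_m(\bar a)\leq C\theta_0^m$ for all $m\geq0$.
\end{proposition}

The proof is given in Subsection \ref{sec43}. We first note some elementary properties. By \eqref{e:TS},
\begin{equation}\label{e:Lip}
e_m(0)\leq C,\qquad|e_m(c)-e_m(c')|\leq C|c-c'|.
\end{equation}
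By scaling, (H2) and the choice of $l_0$, we have
\begin{equation}\label{e:scale}
\|Z^c_{n,R}(h)\|_4\leq e_{n-l}(c)\,\sE_{R^*}(h)^{1/2}
\end{equation}
whenever $R\in\sQ_l(F)$, $l_0\leq l\leq n$, and $h$ is harmonic in $R^*$.

Now let $\mathcal R\subset\sQ_l(F)$ and $N:=\bigcup_{R\in\mathcal R}R^*$, and let $h$ and $u$ be harmonic in $N$. The Cauchy--Schwarz inequality gives
\begin{equation}\label{e:sub}
\Big|\sum_{R\in\mathcal R}W^c_{n,R}(h,u)\Big|^2\leq C\,\Xi\,\sE^{(n)}_N(u),\qquad\text{where }\Xi:=\sum_{R\in\mathcal R}Z^c_{n,R}(h)^2.
\end{equation}
The variable $Z^c_{n,R}(h)$ depends only on $a|_{L^nR^*}$. By (H3), each term of $\Xi$ is independent of all but a bounded number of the others. So \eqref{e:scale} yields
\begin{equation}\label{e:Xi}
\|\Xi\|_2\leq Ce_{n-l}(c)^2\sE_N(h),\qquad\Var\Xi\leq Ce_{n-l}(c)^4\,\sE_N(h)\max_{R\in\mathcal R}\sE_{R^*}(h).
\end{equation}
In particular, subdividing a cell of level $l_0$, we obtain
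\begin{equation}\label{e:mono}
e_{m+k}(c)\leq Ce_m(c)\quad\text{for all }k\geq0.
\end{equation}

\subsection{Limits of normalized defects}\label{sec42}
In this subsection, we fix arbitrary sequences of laws $\bP_k$ satisfying (H1)--(H3), of integers $m_k\geq0$, and of real numbers $c_k$. Quantities with index $k$ refer to $\bP_k$. We assume that $\eps_k:=e_{m_k}(c_k)>0$, and we put $n_k:=l_0+m_k+k$. The symbol $\lim_k$ denotes the limit along a fixed free ultrafilter.

\smallskip
\noindent(\textbf{\emph{Admissible sequences}}). Let $Q$ be a cell of level at least $l_0$. A sequence $\mathbf u=(u_k)$ of random functions is \emph{admissible at $Q$} if there is an open set $V\supset Q$ such that $u_k$ is a.s.\ $\sE^{(n_k)}$-harmonic in $V$ and
\[
\sup_k\bE\Big[\sE_V^{(n_k)}(u_k)+\int_Vu_k^2\,d\mu_{n_k}\Big]<\infty.
\]
Choose a finite union $V'\subset V$ of cubes of one level with $Q\subset\Int V'$. Let $\sF(V')$ be the completion of $\sF|_{V'}$ in the norm $(\sE_{V'}(f)+\int_{V'}f^2d\mu)^{1/2}$. By \eqref{e:TS}, the functions $f_k:=S_{n_k}u_k$ have bounded second moments in $\sF(V')$ for large $k$. Let $\bar u$ be the weak limit $\lim_k\bE f_k$. Its restriction to $F_Q$ does not depend on $V'$.

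\smallskip
For $h$ harmonic in a neighborhood of $Q$, define
\[
\gamma_Q(h,\mathbf u):=\lim_k\eps_k^{-1}\,\bE W^{c_k}_{n_k,Q}(h,u_k).
\]
This is finite, by \eqref{e:sub} and \eqref{e:Xi} with $l=l_0+k$. The next lemma shows that it depends on $\mathbf u$ only through $\bar u$.

\begin{lemma}\label{L:gamma}
$|\gamma_Q(h,\mathbf u)|^2\leq C\sE_Q(h)\sE_Q(\bar u)$, where $C$ depends only on $F$ and $\Lambda$.
\end{lemma}
\begin{proof}
Let $R$ range over the level $j$ cells in $Q$. We take $j$ so large that $N_j:=\bigcup_RR^*$ lies in $V'$ and $h$ is harmonic near its closure. Put
\[
q_R(f):=L^{jd_w}\inf_b\int_{5R}(f-b)^2d\mu.
\]
By (F3) and \eqref{e:PI}, this is a compact quadratic form on $\sF(V')$, and $q_R\leq C\sE_{R^*}$.

\smallskip
\noindent\textbf{Step 1}. Let $\sG_R$ be the $\sigma$-field generated by $a|_{L^{n_k}R^*}$, and let $u_{k,R}:=\bE[u_k\mid\sG_R]$. The functional $W^{c_k}_{n_k,R}(h,\cdot)$ and the equations expressing harmonicity in $R^*$ are $\sG_R$-measurable. So $u_{k,R}$ is harmonic in $R^*$, and it may replace $u_k$ in $\bE W^{c_k}_{n_k,R}(h,u_k)$. Subdividing $R$ at level $l_0+k$ and using \eqref{e:sub} and \eqref{e:Xi}, we get for large $k$
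\[
\eps_k^{-2}\big|\bE W^{c_k}_{n_k,R}(h,u_k)\big|^2\leq C\sE_{R^*}(h)\,\bE\,\sE^{(n_k)}_{3R}(u_{k,R}).
\]
By \eqref{e:Cac} for $R$, and by \eqref{e:PI} and \eqref{e:TS} at level $n_k$,
\[
\sE^{(n_k)}_{3R}(u_{k,R})\leq Cq_R(S_{n_k}u_{k,R})+CL^{(j-n_k)d_w}\sE^{(n_k)}_{R^*}(u_{k,R}).
\]
The expectation of the last term tends to $0$ as $k\to\infty$. Moreover, $S_{n_k}u_{k,R}=\bE f_k+\Pi_Rf_k$, where $\Pi_R:=\bE[\,\cdot\mid\sG_R]-\bE$. By compactness, $\lim_kq_R(\bE f_k)=q_R(\bar u)$. Summing over $R$, we find
\begin{equation}\label{e:gam}
|\gamma_Q(h,\mathbf u)|^2\leq C\sE_{N_j}(h)\Big(\sE_{N_j}(\bar u)+\lim_kA_j(f_k)\Big),\qquad A_j(f):=\sum_R\bE\,q_R(\Pi_Rf).
\end{equation}

\noindent\textbf{Step 2}. We show that $\lim_kA_j(f_k)\to0$ as $j\to\infty$. Expand $f_k=\sum_i\xi_{k,i}\varphi_i$ in an orthonormal basis of $\sF(V')$, and put $s_i:=\lim_k\bE\xi_{k,i}^2$. Then $\sum_is_i<\infty$. Note that $A_j$ is a squared seminorm, and
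\[
A_j(f)\leq\bE\sum_Rq_R(f)\leq C\,\bE\|f\|^2_{\sF(V')}.
\]
For fixed $j$, the form $\sum_Rq_R$ is compact. So $A_j(\sum_{i>p'}\xi_{k,i}\varphi_i)\to0$ as $p'\to\infty$, uniformly in $k$. It follows that, for all $j$ and $p$,
\[
\lim_kA_j\Big(\sum_{i>p}\xi_{k,i}\varphi_i\Big)\leq C\sum_{i>p}s_i.
\]
It remains to treat a single index $i$. The $\Pi_R$ are orthogonal projections in $L^2(\bP_k)$. By (H3), they split into a bounded number of families of mutually orthogonal projections. Hence
\[
A_j(\xi_{k,i}\varphi_i)=\sum_Rq_R(\varphi_i)\,\bE(\Pi_R\xi_{k,i})^2\leq C\,\bE\xi_{k,i}^2\,\max_R\sE_{R^*}(\varphi_i).
\]
The maximum tends to $0$ as $j\to\infty$, because energy measures have no atoms. This completes Step 2.

The lemma follows by letting $j\to\infty$ in \eqref{e:gam} and using (F2).
\end{proof}

\begin{lemma}\label{L:beta}
There is $\beta\in\R$ such that $\gamma_Q(h,\mathbf u)=\beta\sE_Q(h,\bar u)$ for all $Q$, $h$ and $\mathbf u$ as above.
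\end{lemma}
\begin{proof}
Let $D^1_Q\subset\sH_Q$ be the linear space of all $\partial_Qh$ with $h$ harmonic near $Q$. Let $D^2_Q$ be the linear space of all $\partial_Q\bar u$ with $\mathbf u$ admissible at $Q$. By Lemma \ref{L:gamma}, $\gamma_Q$ is a well-defined bilinear form on $D^1_Q\times D^2_Q$, with norm bounded independently of $Q$.

For $i=1,2$, the sums $\bigoplus_RD^i_R$ over the level $j$ cells $R\subset Q$ increase with $j$. Let $\sH^i_Q$ be the closure of their union. Since $\gamma$ is additive over cells, the forms $\sum_R\gamma_R$ are consistent and define a bounded form on $\sH^1_Q\times\sH^2_Q$. Composing it with the orthogonal projections onto these subspaces gives a form $\<X_Q\,\cdot,\cdot\>$ on $\sH_Q$. As $\sH^i_Q=\bigoplus_R\sH^i_R$, we have $X_Q=\bigoplus_RX_R$.

By (F2), the spaces $D^i_R$ with $R\subset\Int Q$ already span a dense subspace of $\sH^i_Q$. For such $R$, we may restrict $h$ and $\mathbf u$ to a neighborhood of $R$ inside $Q$. If $Q+t$ is another cell, we translate $h$ by $t$, and replace $u_k(a)$ by the translate of $u_k(a(\cdot+L^{n_k}t))$ by $t$. For large $k$ we have $L^{n_k}t\in\Z^d$. So by (H2), this operation preserves admissibility and the value of $\gamma$, and it translates $\bar u$. Thus translation carries $X_Q$ to $X_{Q+t}$. The operators $X_Q$ therefore define an element of $\sA$, which is a scalar by Proposition \ref{P:rigid}.
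\end{proof}

\subsection{Proof of Proposition \ref{P:decay}}\label{sec43}

\begin{lemma}\label{L:contr}
There is $k_0\geq1$, depending only on $F$ and $\Lambda$, with the following property. For all $m\geq0$ and $c\in\R$, there is $c'\in\R$ such that
\[
|c'-c|\leq k_0e_m(c)\quad\text{and}\quad e_{m+k_0}(c')\leq\tfrac12e_m(c).
\]
\end{lemma}
\begin{proof}
Suppose not. Then for each $k$ there are $\bP_k$, $m_k$ and $c_k$ such that $e_{m_k+k}(c')>\eps_k/2$ whenever $|c'-c_k|\leq k\eps_k$, where $\eps_k=e_{m_k}(c_k)$. By \eqref{e:mono}, $\eps_k>0$. Take $\beta$ from Lemma \ref{L:beta} and put $c_k':=c_k+\beta\eps_k$. By \eqref{e:Lip}, $e_{m_k}(c_k')\leq C\eps_k$.

For $k\geq|\beta|$, there are $Q\in\sQ_{l_0}(F)$ and a function $g_k$, harmonic in $Q^*$, such that
\begin{equation}\label{e:contra}
\sE_{Q^*}(g_k)\leq1,\qquad\|Z^{c_k'}_{n_k,Q}(g_k)\|_4>\eps_k/2.
\end{equation}
Along the ultrafilter, $Q$ is constant. After subtracting constants, $g_k$ converges in energy on $3Q$ to a function $h$ that is harmonic in $\Int(3Q)$. Subdivide $Q$ at level $l_0+k$. For large $k$, \eqref{e:sub} and \eqref{e:Xi} give
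\[
\|Z^{c_k'}_{n_k,Q}(g_k-h)\|_4\leq C\eps_k\,\sE_{3Q}(g_k-h)^{1/2}.
\]
To contradict \eqref{e:contra}, it is therefore enough to show that $\zeta_k:=\eps_k^{-1}Z^{c_k'}_{n_k,Q}(h)$ satisfies $\lim_k\bE\zeta_k^4=0$.

Let $u_k$ attain the supremum defining $Z^{c_k'}_{n_k,Q}(h)$, with $W^{c_k'}_{n_k,Q}(h,u_k)\geq0$ and with mean zero on $Q$. By \eqref{e:PI}, $\mathbf u=(u_k)$ is admissible at $Q$. Lemma \ref{L:beta} gives
\[
\lim_k\bE\zeta_k=\gamma_Q(h,\mathbf u)-\beta\lim_k\sE_Q(h,\bE S_{n_k}u_k)=0.
\]
By \eqref{e:sub}, \eqref{e:Xi} and (F2), there are random variables $\Xi_k\geq\zeta_k^2$ and a constant $A$ with $\bE\Xi_k\leq A$ and $\Var\Xi_k\to0$. Distinguishing the cases $\zeta_k^2\leq2A$ and $\zeta_k^2>2A$, we see that
\[
\zeta_k^4\leq(2A)^{3/2}\zeta_k+4(\Xi_k-\bE\Xi_k)^2.
\]
So $\lim_k\bE\zeta_k^4=0$, as required.
\end{proof}

\begin{proof}[Proof of Proposition \ref{P:decay}]
Start from $c_0=0$ and iterate Lemma \ref{L:contr}. This gives numbers $c_j$ with $e_{jk_0}(c_j)\leq C2^{-j}$ and $|c_{j+1}-c_j|\leq C2^{-j}$. Let $\bar a:=\lim_jc_j$. By \eqref{e:Lip} and \eqref{e:mono}, the proposition holds with $\theta_0=2^{-1/k_0}$.
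\end{proof}

\section{Convergence of resistances and diffusions}\label{sec5}

In this section, we prove Theorems \ref{T:1} and \ref{T:2}. We fix $c=\bar a$ from Proposition \ref{P:decay} and drop it from the notation. The constant $\theta\in(0,1)$ may increase from line to line. It suffices to consider large $n$.

\begin{proof}[Proof of Theorem \ref{T:1}]
We treat $i=1$; the other directions are identical. Let $u_n$ be the minimizer in the $W^{1,2}$-closure of the class in \eqref{e:R}. In the definitions of $T_nh_1$ and $S_nu_n$, replace the vertex values on $\{x_1=0\}$ by $0$ and those on $\{x_1=1\}$ by $1$. Call the resulting functions $\tilde h$ and $\tilde u$. They are competitors for $R_{n,1}$ and $R_F$, respectively. Hence
\begin{equation}\label{e:pair}
\sE^{(n)}(\tilde h,u_n)=R_{n,1}^{-1},\qquad\sE(h_1,\tilde u)=R_F^{-1}.
\end{equation}
The modifications are supported within distance $L^{-n}$ of the two facets. By \eqref{e:bP}, its Euclidean analogue and Lemma \ref{L:h}(a),
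\[
\sE^{(n)}(\tilde h-T_nh_1)\leq C2^{-n},\qquad\sE(\tilde u-S_nu_n)\leq C\sE^{(n)}(u_n).
\]
Together with \eqref{e:TS}, this gives $R_{n,1}^{-1}\leq\sE^{(n)}(\tilde h)\leq C$ and $R_F^{-1}\leq\sE(\tilde u)\leq CR_{n,1}^{-1}$. So $R_{n,1}\in[C^{-1},C]$. By \eqref{e:pair} and Lemma \ref{L:h}(a) again,
\begin{equation}\label{e:RW}
\big|R_{n,1}^{-1}-\bar aR_F^{-1}\big|\leq|W_{n,F_0}(h_1,u_n)|+C2^{-n/2}.
\end{equation}

Call a cell $Q$ of level between $l_0$ and $n$ \emph{good} if $Q^*$ misses $\{x_1=0\}$ and $\{x_1=1\}$. Both $h_1$ and $u_n$ are then harmonic in $Q^*$. The maximal good cells, together with the level $n$ cells that are not good, tile $F_n$. If $Q$ is a tile of level $l$, then $Q^*$ lies within distance $CL^{-l}$ of the two hyperplanes. By Lemma \ref{L:h}(a), the energy of $h_1$ in that region is at most $C2^{-l}$. We apply \eqref{e:sub}, \eqref{e:Xi} and Proposition \ref{P:decay} to the good tiles of each level, and \eqref{e:TS} to the other tiles. This gives
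\[
\|W_{n,F_0}(h_1,u_n)\|_4\leq C\sum_{l=l_0}^n\theta_0^{n-l}2^{-l/2}+C2^{-n/2}\leq C\theta^n.
\]
By \eqref{e:RW}, $\|R_{n,1}^{-1}-\bar aR_F^{-1}\|_4\leq C\theta^n$. Since $R_{n,1}\in[C^{-1},C]$, it follows that $\bar a\geq C^{-1}$. Taking reciprocals proves the theorem.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T:2}]
Norms without a subscript are $L^2$ norms or the corresponding operator norms. Put $D_n:=J_nU-U_nJ_n$.

(a) Fix a non-random $g\in L^2(F;\mu)$ with $\|g\|=1$, and let $f=Ug$. Let $g'\in L^2(F_n;\mu_n)$ be arbitrary with $\|g'\|=1$, and let $u=U_ng'$. By the resolvent equations and \eqref{e:TS},
\[
W_{n,F_0}(f,u)=\<T_nf,g'-u\>-\<g-f,S_nu\>=\<D_ng,g'\>+O(L^{-nd_w/2}).
\]
Let $l=\lfloor n/2\rfloor$. On each $Q\in\sQ_l(F)$, replace $f$ and $u$ by $f^Q$ and $u^Q$. Lemma \ref{L:repl} and \eqref{e:TS} give
\[
|W_{n,F_0}(f,u)|\leq C\Big(\sum_QZ_{n,Q}(f^Q)^2\Big)^{1/2}+CL^{-ld_w/2}.
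\]
The right side does not involve $g'$. Hence, by \eqref{e:scale} and Proposition \ref{P:decay},
\begin{equation}\label{e:Dg}
\big\|\,\|D_ng\|\,\big\|_4\leq C\theta^n.
\end{equation}

For $l_0\leq j\leq n$, let $E_j$ be the projection, in either $L^2$ space, onto the functions that are constant on each cell of level $j$. By \eqref{e:PI} and self-adjointness,
\[
\|U(1-E_j)\|+\|U_n(1-E_j)\|\leq CL^{-jd_w/2}.
\]
Moreover, $J_nE_j=E_jJ_n$, and $(U_n-J_nUJ_n^*)J_ng=-D_ng$ if $g=E_jg$. Applying \eqref{e:Dg} to the normalized indicators of the $m_F^j$ cells, we obtain
\[
\big\|\,\|U_n-J_nUJ_n^*\|+\|D_n\|\,\big\|_4\leq CL^{-jd_w/2}+Cm_F^j\theta^n.
\]
Taking $j=\lfloor\delta n\rfloor$ with $\delta>0$ small proves (a), and the same bound for $\|D_n\|$.

(b) The function $s\mapsto e^{t-t/s}$ on $(0,1]$ extends to some $\Phi\in C_c^\infty(\R)$. Duhamel's formula gives $\|J_ne^{i\xi U}-e^{i\xi U_n}J_n\|\leq|\xi|\,\|D_n\|$. By Fourier inversion for $\Phi$,
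\[
\|J_ne^{-\bar at\sL}-e^{-t\sL_n}J_n\|\leq C_t\|D_n\|.
\]
So the averages of $p_n(t,\cdot,\cdot)$ and $p(\bar at,\cdot,\cdot)$ over a product of two level $j$ cells differ by at most $C_tm_F^j\|D_n\|$. By the uniform heat kernel estimates of Subsection \ref{sec22}, these kernels are H\"older continuous, uniformly in $n$ and $a$, with an exponent $\alpha>0$ depending only on $F$ and $\Lambda$. Thus the supremum in (b) is at most $C_t(L^{-\alpha j}+m_F^j\|D_n\|)$. We again take $j=\lfloor\delta n\rfloor$ with $\delta$ small.

(c) By the Borel--Cantelli lemma, $\|D_n\|\to0$ for $\bP$-a.e.\ $a$. Fix such an $a$. Convergence of the resolvents implies Mosco convergence \cite[Theorem 2.4]{KS}. By the proof of (b), the heat kernels converge uniformly for every $t>0$. Together with their equicontinuity and the weak convergence of $\mu_n$, this gives convergence of the finite dimensional distributions. Tightness follows from the uniform heat kernel upper bounds.
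\end{proof}

We end this section by showing that the convergence is in general no faster than exponential. The argument is a variance bound of the type used by Wehr \cite{We} on lattices.

\begin{proposition}\label{P:lower}
Let $a=\omega_z\mathrm{Id}$ on $z+[0,1)^d$, where the $\omega_z$, $z\in\Z^d$, are independent and uniform on $\{1,2\}$. Then $\Var R_{n,1}\geq C^{-1}m_F^{-n}$.
\end{proposition}
\begin{proof}
Fix $Q\in\sQ_n(F)$. For $s=1,2$, let $\mathcal C_Q^s$ and $u^s$ be the value of $R_{n,1}^{-1}$ and the minimizer when the conductivity in $Q$ is reset to $s$. Let $\sE^0_Q$ be the energy in $Q$ for conductivity $1$. Using $u^2$ as a competitor gives $\mathcal C_Q^2-\mathcal C_Q^1\geq\sE^0_Q(u^2)$. Testing both equations with $w=u^1-u^2$ gives $\sE^0_Q(w)\leq\sE^0_Q(u^2,w)$, and so $\sE^0_Q(u^1)\leq4\sE^0_Q(u^2)$. Thus $\mathcal C_Q^2-\mathcal C_Q^1\geq\frac14\sE_Q^{(n)}(u_n)$. The variables $2\omega_z-3$ are centered and orthonormal. By the Bessel and Cauchy--Schwarz inequalities,
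\[
\Var R_{n,1}^{-1}\geq\frac14\sum_Q\big(\bE[\mathcal C_Q^2-\mathcal C_Q^1]\big)^2\geq\frac{(\bE R_{n,1}^{-1})^2}{64\,m_F^n}.
\]
Since $R_{n,1}\in[C^{-1},C]$, the proposition follows.
\end{proof}

\appendix

\section{Harmonic functions near a face}\label{secA}

In this appendix, we derive the boundary estimates used in Section \ref{sec3}.

\begin{lemma}\label{L:sub}
Let $u\geq0$ be continuous and of locally finite energy on an open set. If $u$ is harmonic on $\{u>0\}$, then $u$ is subharmonic.
\end{lemma}
\begin{proof}
Let $\varphi\geq0$ be a test function. Testing harmonicity with $\varphi\cdot(1\wedge u/t)$ gives $\int(1\wedge u/t)\,d\mu_{\<u,\varphi\>}\leq0$. Let $t\to0$, and recall that $\mu_{\<u\>}(\{u=0\})=0$.
\end{proof}

For an open subset $V$ of $F$ or $K$, let $\sD(V)$ be the space of locally bounded functions of locally finite energy on $V$ that vanish quasi-everywhere on $\Sigma_1$ and are harmonic off $\Sigma_1$. Let $\sD_+(V)$ consist of those that are positive off $\Sigma_1$.

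\begin{proposition}\label{P:BHP}
\begin{enumerate}
\item[\rm(a)] If $u\in\sD(V)$ and $v\in\sD_+(V)$, then $u/v$ extends continuously to $V$. The extension is positive if $u\in\sD_+(V)$.
\item[\rm(b)] If this extension vanishes on $V\cap\Sigma_1$, then $u$ is harmonic in $V$.
\item[\rm(c)] If $Q$ is a bottom cell of level at least $l_0$ and $u\in\sD_+(F\cap Q^*)$, then $\max_{F_Q}u\leq C\min_{F_Q^{\rm top}}u$.
\item[\rm(d)] Any two functions in $\sD_+(K)$ are proportional.
\end{enumerate}
\end{proposition}
\begin{proof}
We first check that $O:=F\setminus\Sigma_1$ is a uniform domain. This means that any $x,y\in O$ are joined by a curve in $O$, of diameter at most $C|x-y|$, whose points $z$ satisfy $\operatorname{dist}(z,F\setminus O)\geq C^{-1}\min(|z-x|,|z-y|)$.

Let $\mathbf1:=(1,\dots,1)$. By \cite[Lemma A.1]{CC}, we can fix, for each level $1$ cell $Q$, a curve in $O$ from $\Psi_Q(\mathbf1)$ to $\mathbf1$. Let $Q_j(x)$, $j\geq0$, be nested cells containing $x$. The image of one of the fixed curves joins $\Psi_{Q_{j+1}(x)}(\mathbf1)$ to $\Psi_{Q_j(x)}(\mathbf1)$ within $Q_j(x)\cap\{z_1\geq C^{-1}L^{-j}\}$. Let $l\geq0$ be maximal with $|x-y|_\infty<L^{-l}$, or $l=0$ if there is no such integer. Concatenating the pieces with $j\geq l$, we join $x$ to $\Psi_{Q_l(x)}(\mathbf1)$. We do the same for $y$. The cubes $Q_l(x)$ and $Q_l(y)$ have a common vertex with first coordinate at least $L^{-l}$. So the two endpoints are joined along edges of these cubes within $\{z_1\geq L^{-l}\}$. The resulting curve is as required.

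A. Chen \cite[Theorem 1.1]{Ch} proved the scale invariant boundary Harnack principle for uniform domains in complete doubling metric spaces that carry a strongly local regular Dirichlet form satisfying EHI. For $O$, it provides $A,C,r_0$ such that
\begin{equation}\label{e:BHP}
\sup_{O\cap B(z,r)}u/v\leq C\inf_{O\cap B(z,r)}u/v
\end{equation}
whenever $z\in F\cap\Sigma_1$, $r<r_0$, $0\leq u\in\sD(B(z,Ar))$ and $v\in\sD_+(B(z,Ar))$.

(a) In a small ball around $z\in V\cap\Sigma_1$, the function $u$ is the difference of the harmonic extensions of $u^+$ and $u^-$. So $u/v$ is bounded near $z$ by \eqref{e:BHP}. Apply \eqref{e:BHP} to $u-bv$ and $v$, where $b$ is the infimum of $u/v$ on $O\cap B(z,Ar)$. This shows that the oscillation of $u/v$ on $O\cap B(z,r)$ is at most $1-C^{-1}$ times that on $O\cap B(z,Ar)$. Hence $u/v$ has a limit at $z$. Its positivity for $u\in\sD_+(V)$ is immediate from \eqref{e:BHP}. Taking $v=h_1$ shows that the functions in $\sD(V)$ are continuous.

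(b) Let $\varphi\geq0$ be a test function and $\eps>0$. The functions $\eps v\pm u$ are non-negative near $\Sigma_1\cap\operatorname{supp}\varphi$, so they are subharmonic there by Lemma \ref{L:sub}. They are harmonic off $\Sigma_1$. Hence $\sE(\eps v\pm u,\varphi)\leq0$. Now let $\eps\to0$.

(c) Fix $Q$. By \eqref{e:BHP}, and by EHI along finite chains of balls in the connected set $F_Q\setminus\Sigma_1$, the quotient $u/h_1$ varies on $F_Q$ by at most a factor that does not depend on $u$. This gives (c) with a constant depending on $Q$. By scaling, the best constant depends only on the pattern of $Q$.

(d) Let $u,v\in\sD_+(K)$ and $b:=\inf u/v$. Apply \eqref{e:BHP} at $z=0$ to $(u-bv)(L^n\cdot)$ and $v(L^n\cdot)$, and let $n\to\infty$. We get $\sup(u/v-b)\leq C\inf(u/v-b)=0$.
\end{proof}

\section{The arrangement of cells}\label{secB}

In this appendix, we prove the combinatorial facts used in Section \ref{sec3}. Recall the integer $d_0$ defined before Lemma \ref{L:v}.

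\begin{lemma}\label{L:geo}
\begin{enumerate}
\item[\rm(a)] Any two cells of level $l$ that contain a point $z$ are joined by a chain of such cells in which consecutive members share a facet.
\item[\rm(b)] There are a level $l$ and a point $z\in L^{-l}\Z^d$, in the relative interior of the facet $F_0\cap\Sigma_1$, with the following property. The level $l$ cells containing $z$ are exactly the $2^{d_0}$ cubes obtained from one of them by reflections in $d_0$ hyperplanes $\{x_i=z_i\}$ with $i\neq1$.
\item[\rm(c)] There are a bottom cell $Q$ of level $1$ and an integer $1\leq s<L$ such that $Q+pL^{-1}e_1$ is a cell for $0\leq p<s$, but not for $p=s$.
\end{enumerate}
\end{lemma}
\begin{proof}
(a) For $l=1$, consider the face of the level $1$ grid that has $z$ in its relative interior. Apply (SC3) to a small cube in $F_0$ around a point of that face. The cells containing $z$ have a union with connected interior there, so they are connected through facets. For $l>1$, the assertion holds inside each level $1$ cell by induction. Two level $1$ cells that contain $z$ and share a facet are mirror images of each other. So they contain two level $l$ cells that contain $z$ and share a facet. This proves (a).

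(b) For $j=d-1,d-2,\dots,d_0$, we find a cell $R$ and a $j$-dimensional face $E$ of $R$ with the following property: the relative interior of $E$ lies in that of $F_0\cap\Sigma_1$, and meets no other cell of the level of $R$. For $j=d-1$, take $R=F_0$.

Suppose that $R$ and $E$ have been found and $j>d_0$. The cubes of the next level in $R$ that meet $E$ form a $j$-dimensional array. It contains both cells and non-cells, and hence a cell $R'$ adjacent to a non-cell $R''$. Then $R'$ and $E\cap R'\cap R''$ have the property for $j-1$.

When $j=d_0$, all cubes in the array are cells. Take for $z$ a vertex of the array in the relative interior of $E$.

(c) Some level $1$ cube in $F_0$ that meets the face $[0,1]^{d_0+1}\times\{0\}^{d-d_0-1}$ is not a cell. The first cube of its column in direction $e_1$ meets a $d_0$-dimensional face of $F_0$, so it is a cell. Follow this column up to its first non-cell.
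\end{proof}

\end{document}
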